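# Low-Rank Approximation of Positive Tensors of Any Rank and Order in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tensor of order $p$ has exponentially many entries, and its best low-rank approximation is NP-hard to compute. We show that the error of that approximation can nevertheless be attained in polynomial time, provided the answer may be written as a tensor train. Given noisy access to an arbitrary bounded tensor, our algorithm reads $\mathrm{poly}(p,k,1/\epsilon)$ fibers at locations fixed in advance. Its mean squared error exceeds that of the best rank-$k$ tensor by at most $\epsilon$. No rank, incoherence or conditioning assumption is placed on the input. The method extends to smooth convex losses. For positive tensors under the I-divergence, it matches the best hierarchical decomposition over all simplicial complexes of a given effective dimension, and so it completes such tensors without knowing the complex. Independent random entries cannot give these guarantees unless noisy parities are easy to learn. We close with two consequences for learning with membership queries under any product distribution. Halfspaces are agnostically learnable in fully polynomial time. Depth-two majority circuits, including intersections of polynomially many halfspaces, are learnable in polynomial time.

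## 1. Introduction

A tensor $\psi$ of order $p$ assigns a real number $\psi_x$ to each index $x=(x_1,\ldots,x_p)$ in $\mathcal R=[r_1]\times\cdots\times[r_p]$. We write $r=\max_i r_i$. A *fiber* is the set of entries obtained by fixing all indices but one. The (CP) *rank* of $\psi$ is the least number of products $v_1\otimes\cdots\otimes v_p$ that sum to $\psi$.

A rank-$k$ tensor has at most $kpr$ parameters, so one would like to approximate a given tensor in time polynomial in $k$, $p$ and $r$. There are three obstacles. A best approximation need not exist [6], it is NP-hard to find even for $k=1$ [14], and there is no time to read more than a vanishing fraction of the entries.

Aswani [1] overcame these obstacles for positive tensors in special cases. Under the I-divergence, his algorithm finds the best rank-1 approximation, and more generally the best hierarchical decomposition along a *known* simplicial complex. He learns the complex when it is a partition satisfying an incoherence condition, and leaves general complexes open. His guarantees do not cover general tensors of rank two or more. Later work handles every nonnegative rank by solving NP-hard integer programs [5]. Polynomial-time completion methods for general tensors use about $r^{p/2}$ random entries [3].

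This paper obtains polynomial time for every rank and every unknown complex. After the definitions in §2, we show in §3 that $O((pk/\epsilon)^4\sum_i r_i)$ entries of *any* bounded tensor suffice to come within $\epsilon$ of the best rank-$k$ error (Theorem 3.3 and Corollary 3.4). Section 4 extends this to convex losses and to hierarchical decompositions (Theorem 4.1 and Corollary 4.2). We change the problem in two ways. The output is a tensor train of polynomial size, which avoids the NP-hardness above. The entries are also sampled in correlated pairs of fibers, and Proposition 4.4 explains why independent entries should not suffice.

The algorithm combines two known ideas. The first is to build nested subspaces one index at a time, as in the TT-SVD of Oseledets [27]. The second is to estimate a second moment from two entries that share a suffix, as Goldreich and Levin [9] and Kushilevitz and Mansour [22] do for Fourier coefficients. What makes the combination work is that orthonormality of the learned basis alone controls the variance of the estimate. Errors therefore add over the $p$ indices instead of multiplying.

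Earlier tensor methods need more access or more assumptions. TT-SVD and its sketched versions [24] read all nonzero entries. Cross approximation [28, 29] reads few entries, but its error bounds presuppose good pivots in exponentially large matrices. The principal component methods of [12, 26] also build nested subspaces from point evaluations, with quasi-optimality constants that accumulate from stage to stage. Completion from designed samples [21, 23] assumes an incoherent low-rank tensor. The closest guarantee we know is that of Bakshi et al. [2], who use nested subspaces to learn matrix product states agnostically. Their input consists of copies of a quantum state, on which projections can be applied directly.

Section 5 treats prediction from categorical variables, where reading an entry is a membership query. We learn halfspaces agnostically in time $\mathrm{poly}(p,r,1/\epsilon)$, and intersections of $s$ halfspaces in time $\mathrm{poly}(p,r,s,1/\epsilon)$. To our knowledge, neither problem had a polynomial-time algorithm, even under the uniform or the Gaussian distribution.

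## 2. Low-Rank Structure of Positive Tensors

This section defines one notion of low rank that covers all the models we compete with.

### 2.1. Definition

Fix a product distribution $\pi=\pi_1\otimes\cdots\otimes\pi_p$ on $\mathcal R$, and discard index values of probability zero. Tensors are functions on $\mathcal R$, with
$$\langle f,h\rangle=\mathbb E_{x\sim\pi}(f_xh_x),\qquad \|f\|^2=\langle f,f\rangle .$$
For uniform $\pi$, the quantity $\|\psi-h\|^2$ is the mean squared error over all entries.

For $1\le i<p$, the $i$-th *unfolding* of $h$ is the matrix with entries $\sqrt{\pi(x)}\,h_x$, rows indexed by $(x_1,\ldots,x_i)$, and columns indexed by $(x_{i+1},\ldots,x_p)$. Let $\sigma^{(i)}_1(h)\ge\sigma^{(i)}_2(h)\ge\cdots$ be its singular values, padded with zeros. Set
$$\tau_k(h)^2=\sum_{i<p}\ \sum_{l>k}\sigma^{(i)}_l(h)^2 .$$
We say $h$ has *train rank* at most $k$ if $\tau_k(h)=0$.

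A *tensor train of width $K$* is a representation $g_x=A_1(x_1)A_2(x_2)\cdots A_p(x_p)$ by matrices with at most $K$ rows and columns, the first a row vector and the last a column vector [27]. It has at most $K^2\sum_i r_i$ parameters, and an entry can be evaluated in $O(pK^2)$ steps.

We use three standard facts about singular values.

* **(F1)** The least squared distance from $f$ to a tensor whose $i$-th unfolding has rank at most $k$ is $\sum_{l>k}\sigma_l^{(i)}(f)^2$ (Eckart–Young).
* **(F2)** If an orthogonal projection $P$ acts only on the first $i$ indices, then $\sigma_l^{(i)}(Ph)\le\sigma_l^{(i)}(h)$ for all $l$.
* **(F3)** $|\langle f,h\rangle|\le\sigma_1^{(i)}(f)\sum_l\sigma_l^{(i)}(h)$.

### 2.2. CP and Hierarchical Decompositions

Let $\Gamma$ be a simplicial complex on $[p]$ with facets $F_1,\ldots,F_m$. Following [1], a positive tensor $\phi$ has a *hierarchical decomposition* along $\Gamma$ if $\phi_x=\prod_{j=1}^m\theta^{(j)}(x_{F_j})$ for positive arrays $\theta^{(j)}$. Its *effective dimension* is $\rho(\Gamma)=\sum_j\prod_{i\in F_j}r_i$.

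**Proposition 2.1.** *A tensor of rank at most $k$ has train rank at most $k$. If $\phi$ has a hierarchical decomposition along $\Gamma$, then $\log\phi$ has train rank at most $\rho(\Gamma)$.*

*Proof.* Every unfolding of a rank-1 tensor has rank at most one, which gives the first claim. The tensor $\log\theta^{(j)}(x_{F_j})$ is a linear combination of the $\prod_{i\in F_j}r_i$ indicators of the values of $x_{F_j}$, and each indicator has rank one. Summing over $j$ gives the second claim. ∎

Neither bound depends on how the indices are ordered. This is why the algorithm needs no information about $\Gamma$.

### 2.3. Approximate Low-Rank Structure

A *threshold function* is a tensor $h_x=\mathrm{sign}(\sum_i w_i(x_i))$, where the $w_i:[r_i]\to\mathbb R$ are arbitrary and $\mathrm{sign}(0)=1$. On the Boolean cube these are the halfspaces. The following grouping argument is the one used in [11, 25].

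**Proposition 2.2.** *If $h$ is a $\{\pm1\}$-valued function of $d$ threshold functions, then $\tau_{q^d}(h)^2\le4pd/q$ for every integer $q\ge1$.*

*Proof.* Fix $i<p$, and write $x=(v,z)$ with $v=(x_1,\ldots,x_i)$. For the $j$-th threshold function, let $Z_j(v)$ be the set of suffixes $z$ on which it equals $1$. For fixed $j$, these sets are nested as $v$ varies.

Divide $[0,1]$ into $q$ intervals of equal length. Put two prefixes in the same class if, for every $j$, their values of $\mathbb P(z\in Z_j(v))$ lie in the same interval. There are at most $q^d$ classes. By nestedness, two rows $h(v,\cdot)$ in one class disagree with probability at most $d/q$. Replacing each row by a fixed row of its class gives an unfolding of rank at most $q^d$, with squared error at most $4d/q$. Now apply (F1) and sum over $i$. ∎

## 3. Randomized Algorithm for Decompositions and Approximations

We first describe the measurements and the algorithm. We then show that the part of $\psi$ discarded at each index has small singular values. All later guarantees follow from this property.

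### 3.1. Noise and Measurement Model

**A1.** The product distribution $\pi$ is known, and the algorithm may measure any entry $x$. The result is a random variable $y$ whose law depends only on $x$ and whose mean is $\psi_x$. Distinct measurements are independent given their locations.

**A2.** Every measurement satisfies $|y|\le1$.

After rescaling, these assumptions cover exact entries and the bounded multiplicative noise of [1]. Persistent or adversarial errors can be regarded as part of $\psi$, which is arbitrary.

Running times count arithmetic steps, with a symmetric eigendecomposition charged at cubic cost. A backward error in that decomposition only adds to the quantities $\delta_i$ defined below.

### 3.2. The Sweep Algorithm

The parameters are a width $K$ and a sample size $n$. At the start of stage $i$, the algorithm holds a row vector
$$\beta(v)=A_1(x_1)\cdots A_{i-1}(x_{i-1}),\qquad v=(x_1,\ldots,x_{i-1}),$$
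whose $d_{i-1}\le K$ coordinates are orthonormal functions of $v$. Initially $d_0=1$ and $\beta=1$. For $i=1,\ldots,p$, do the following.

1. Repeat $n$ times. Draw two prefixes $v,v'$ and one suffix $z=(x_{i+1},\ldots,x_p)$ independently from $\pi$. For each $s\in[r_i]$, measure the entries $(v,s,z)$ and $(v',s,z)$, obtaining $y_s$ and $y'_s$. Form the vectors $\xi,\xi'\in\mathbb R^{d_{i-1}r_i}$ given by
$$\xi_{a,s}=\beta_a(v)\sqrt{\pi_i(s)}\,y_s,\qquad \xi'_{a,s}=\beta_a(v')\sqrt{\pi_i(s)}\,y'_s .$$
2. If $i<p$, let $\hat C_i$ be the average of the $n$ matrices $\frac12(\xi\xi'^{\mathsf T}+\xi'\xi^{\mathsf T})$. Let $w^1,\ldots,w^{d_i}$ be orthonormal eigenvectors for its $d_i=\min(K,d_{i-1}r_i)$ largest eigenvalues. Set $A_i(s)_{ab}=w^b_{a,s}/\sqrt{\pi_i(s)}$.
3. If $i=p$, let $\hat c$ be the average of the $n$ vectors $\xi$. Set $A_p(s)_a=\hat c_{a,s}/\sqrt{\pi_p(s)}$.

The output is $g_x=A_1(x_1)\cdots A_p(x_p)$. Because $\pi$ is a product distribution, the functions
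$$\beta_a(v)\,\mathbb 1\{x_i=s\}/\sqrt{\pi_i(s)}\tag{3.1}$$
are orthonormal. Hence step 2 preserves orthonormality exactly, however poor the estimate $\hat C_i$ may be. For the same reason, $\|g\|=|\hat c|$.

The algorithm reads at most $2n\sum_ir_i$ entries, at locations that do not depend on any measured value. It takes $O(pnK^2(p+r^2)+pK^3r^3)$ steps.

### 3.3. Error Properties of the Sweep

Let $\Pi_0$ be the identity. For $1\le i<p$, let $\Pi_i$ act on the first $i$ indices as the orthogonal projection onto the span of the coordinates of $A_1(x_1)\cdots A_i(x_i)$. The ranges of the $\Pi_i$ decrease with $i$. Therefore
$$P_i=\Pi_{i-1}-\Pi_i\qquad(1\le i<p)$$
is an orthogonal projection acting only on the first $i$ indices. The projections $P_1,\ldots,P_{p-1},\Pi_{p-1}$ are mutually orthogonal and sum to the identity. Since $g$ lies in the range of $\Pi_{p-1}$, we have the orthogonal decomposition
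$$\psi-g=\sum_{i<p}P_i\psi+e,\qquad e=\Pi_{p-1}\psi-g.\tag{3.2}$$

At stage $i$, let $c(z)$ be the vector of coefficients of $\psi(\cdot,z)$ with respect to the functions (3.1). For $i<p$, put $C_i=\mathbb E_z\,c(z)c(z)^{\mathsf T}$ and $\delta_i=\|\hat C_i-C_i\|_{\mathrm{op}}$. The total sampling error is
$$\zeta=\sum_{i<p}\delta_i+\|e\|^2 .$$

**Proposition 3.1.** *Under* **A1**, **A2**, *we have $\mathbb E\zeta\le pK/\sqrt n$.*

*Proof.* Condition on the stages before $i$. Given $z$, the vectors $\xi$ and $\xi'$ are independent, and each has mean $c(z)$. Thus $\mathbb E\,\xi\xi'^{\mathsf T}=C_i$.

By **A2**, $|\xi|\le|\beta(v)|$ and $|\xi'|\le|\beta(v')|$. The prefixes are independent, and orthonormality gives $\mathbb E|\beta(v)|^2=d_{i-1}\le K$. Therefore
$$\mathbb E\|\xi\xi'^{\mathsf T}\|_F^2\le\mathbb E|\beta(v)|^2\cdot\mathbb E|\beta(v')|^2\le K^2 .$$
Symmetrizing does not increase the Frobenius norm. Averaging $n$ independent copies gives $\mathbb E\delta_i^2\le K^2/n$, and so $\mathbb E\delta_i\le K/\sqrt n$.

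At stage $p$ there is no suffix, and $\|e\|=|c-\hat c|$. Hence $\mathbb E\|e\|^2\le K/n$. Adding the $p$ bounds proves the claim. ∎

The functions $\beta_a$ may take exponentially large values. The proof is unaffected, because using two independent prefixes removes any need for fourth moments.

**Proposition 3.2.** *For all $i<p$ and $l\ge1$,*
$$\sigma_l^{(i)}(P_i\psi)^2\le\sigma^{(i)}_{K+l}(\psi)^2+2\delta_i .$$

*Proof.* If $d_{i-1}r_i\le K$, then $P_i=0$. Otherwise, let $W$ be the orthogonal complement of $w^1,\ldots,w^K$ in $\mathbb R^{d_{i-1}r_i}$. Write $\lambda_l$ for the $l$-th largest eigenvalue.

The nonzero squared singular values of the $i$-th unfolding of $\Pi_{i-1}\psi$ are the nonzero eigenvalues of $C_i$. Those of $P_i\psi$ are the nonzero eigenvalues of the compression of $C_i$ to $W$. The claim is therefore trivial for $l>\dim W$.

The compression of $\hat C_i$ to $W$ has eigenvalues $\lambda_{K+l}(\hat C_i)$. Two applications of Weyl's inequality give
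$$\sigma_l^{(i)}(P_i\psi)^2\le\lambda_{K+l}(\hat C_i)+\delta_i\le\lambda_{K+l}(C_i)+2\delta_i .$$
Finally, $\lambda_{K+l}(C_i)=\sigma_{K+l}^{(i)}(\Pi_{i-1}\psi)^2\le\sigma^{(i)}_{K+l}(\psi)^2$ by (F2). ∎

### 3.4. Polynomial-Time Low-Rank Approximation

**Theorem 3.3.** *Suppose* **A1**, **A2** *hold. For every $1\le k\le K$ and every tensor $h$ of train rank at most $k$, the output of the sweep satisfies*
$$\|\psi-g\|^2\le\Big(1+\frac{(p-1)k}{K}\Big)\|\psi-h\|^2+2k\zeta,$$
*where $\mathbb E\zeta\le pK/\sqrt n$.*

*Proof.* By (F2), the $i$-th unfolding of $P_ih$ has rank at most $k$. So (F1) and Proposition 3.2 give
$$\|P_i\psi\|^2\le\|P_i(\psi-h)\|^2+\sum_{l\le k}\sigma^{(i)}_l(P_i\psi)^2\le\|P_i(\psi-h)\|^2+\sum_{l=K+1}^{K+k}\sigma^{(i)}_l(\psi)^2+2k\delta_i .$$
The last sum consists of the $k$ smallest of the $K$ terms with $k<l\le K+k$. By (F1), those $K$ terms total at most $\|\psi-h\|^2$. The sum is therefore at most $(k/K)\|\psi-h\|^2$.

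Now add over $i<p$, and use $\sum_i\|P_i(\psi-h)\|^2\le\|\psi-h\|^2$ together with (3.2). ∎

Let $\mathrm{opt}_k$ be the infimum of $\|\psi-h\|^2$ over tensors $h$ of train rank at most $k$. By Proposition 2.1, it is no larger than the infimum over tensors of rank at most $k$, whether or not that infimum is attained.

**Corollary 3.4.** *Suppose* **A1**, **A2** *hold, and let $0<\epsilon\le1$. Each of the following can be computed in time polynomial in $p,r,k,1/\epsilon$:*

*(i) a tensor train $g$ of width $\lceil3pk/\epsilon\rceil$ with $\mathbb E\|\psi-g\|^2\le\mathrm{opt}_k+\epsilon$, from $O((pk/\epsilon)^4\sum_ir_i)$ entries;*

*(ii) a tensor train $g$ of width $k$ with $\mathbb E\|\psi-g\|^2\le p\cdot\mathrm{opt}_k+\epsilon$, from $O(p^2k^4\epsilon^{-2}\sum_ir_i)$ entries.*

*Proof.* For (i), take $K=\lceil3pk/\epsilon\rceil$ and $n=K^4$. Since $\mathrm{opt}_k\le\|\psi\|^2\le1$, the expected excess is at most $3pk/K$. For (ii), take $K=k$ and $n=\lceil(2pk^2/\epsilon)^2\rceil$. ∎

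For comparison with (ii), TT-SVD guarantees the factor $p-1$ after reading every entry [27]. The bound of Theorem 3.3 also holds with high probability, by Markov's inequality for $\zeta$.

### 3.5. Correlation of the Residual

The next section needs a second property of the sweep: its residual is nearly orthogonal to every tensor that is close to low train rank. Define
$$\mathcal D(k,t)=\{h:\ \|h\|\le1,\ \tau_k(h)\le t\}.$$

**Proposition 3.5.** *Under* **A1**, **A2**, *for all $k\ge1$, $t\ge0$ and $h\in\mathcal D(k,t)$,*
$$|\langle\psi-g,h\rangle|\le\sqrt{k(p/K+2\zeta)}+t+\sqrt\zeta .$$

*Proof.* Since $\|\psi\|\le1$, we have $\sigma^{(i)}_{K+1}(\psi)^2\le1/K$. Proposition 3.2 then gives $\sigma_1^{(i)}(P_i\psi)^2\le1/K+2\delta_i$.

Put $t_i^2=\sum_{l>k}\sigma_l^{(i)}(h)^2$. Split the $i$-th unfolding of $P_ih$ into its top $k$ singular components and a remainder. The top $k$ singular values sum to at most $\sqrt k\,\|P_ih\|$, and the remainder has norm at most $t_i$ by (F2). Applying (F3) to the first part and Cauchy–Schwarz to the second gives
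$$|\langle P_i\psi,h\rangle|=|\langle P_i\psi,P_ih\rangle|\le\sqrt{k(1/K+2\delta_i)}\,\|P_ih\|+\|P_i\psi\|\,t_i .$$
Sum over $i$ with Cauchy–Schwarz, using $\sum_i\|P_ih\|^2\le1$, $\sum_i\|P_i\psi\|^2\le1$ and $\sum_it_i^2\le t^2$. The last term of (3.2) contributes at most $\|e\|\le\sqrt\zeta$. ∎

## 4. General Loss Functions and Tensor Completion

We now minimize a risk $R(u)=\mathbb E\,\ell(y,u_x)$, where $x\sim\pi$ and $y$ is a measurement at $x$. The competitors are the tensors in
$$\mathcal H(k,t,B)=\Big\{\sum_jw_jh_j:\ h_j\in\mathcal D(k,t),\ \sum_j|w_j|\le B\Big\}.$$
In place of **A2** we assume the following.

**A3.** For each possible $y$, the loss $\ell(y,\cdot)$ is convex and differentiable on $\mathbb R$. Its derivative $\ell'$ is efficiently computable, bounded by $G$ in absolute value, and $L$-Lipschitz.

### 4.1. Algorithm for Convex Losses

Bugg, Chen and Aswani [5] use the Frank–Wolfe method, solving an integer program for each step direction. However, a direction need not belong to the competitor class. It only has to have bounded norm and be nearly as good as every competitor, as is familiar from agnostic boosting [8, 13, 17]. The sweep supplies such a direction.

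Set $u_0=0$. For $m=0,\ldots,T-1$, do the following.

1. Run the sweep with width $K$ and $n=K^4$, replacing each measurement $y$ at $x$ by $\ell'(y,u_m(x))/G$. Call the output $g_m$.
2. Set $a_m=-Bg_m/\|g_m\|$, or $a_m=0$ if $g_m=0$.
3. Set $u_{m+1}=(mu_m+a_m)/(m+1)$.

The output $u_T$ is a tensor train of width at most $TK$. All measurement locations can again be drawn in advance.

**Theorem 4.1.** *Under* **A1**, **A3**, *for all $k\ge1$ and $t\ge0$,*
$$\mathbb ER(u_T)\le\inf_{h\in\mathcal H(k,t,B)}R(h)+GB\Big(5\sqrt{\frac{kp}K}+t\Big)+\frac{2LB^2(1+\ln T)}T .$$
*In particular, if $t\le\epsilon/(3GB)$, then expected excess risk at most $\epsilon$ is attained in time polynomial in $p,r,k,G,L,B,1/\epsilon$.*

*Proof.* Fix a round $m$, and let $f_x=\mathbb E[\ell'(y,u_m(x))\mid x]/G$. Then $Gf$ is the gradient of $R$ at $u_m$. The modified measurements satisfy **A1** and **A2** for the tensor $f$. Let $\zeta_m$ be the sampling error of this sweep.

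By (3.2), $\langle f,g_m\rangle=\|g_m\|^2+\langle e,g_m\rangle$. Hence
$$\langle f,a_m\rangle\le-B\|g_m\|+B\sqrt{\zeta_m}.$$
Every $h\in\mathcal H(k,t,B)$ has $\|h\|\le B$, so Proposition 3.5 gives
$$\langle f,h\rangle\ge-B\|g_m\|-B\Big(\sqrt{k(p/K+2\zeta_m)}+t+\sqrt{\zeta_m}\Big).$$
Subtracting, we get
$$\langle f,a_m-h\rangle\le B\gamma_m,\qquad\gamma_m=\sqrt{kp/K}+4\sqrt{k\zeta_m}+t.\tag{4.1}$$
Proposition 3.1 gives $\mathbb E\zeta_m\le p/K$, and therefore $\mathbb E\gamma_m\le5\sqrt{kp/K}+t$.

The rest is the usual Frank–Wolfe analysis [16]. Put $\Delta_m=R(u_m)-R(h)$. Convexity and (4.1) give $G\langle f,a_m-u_m\rangle\le-\Delta_m+GB\gamma_m$. Since $\|a_m-u_m\|\le2B$ and $\ell'$ is $L$-Lipschitz,
$$\Delta_{m+1}\le\Delta_m+\frac{-\Delta_m+GB\gamma_m}{m+1}+\frac{2LB^2}{(m+1)^2}.$$
Equivalently, $(m+1)\Delta_{m+1}\le m\Delta_m+GB\gamma_m+2LB^2/(m+1)$. Summing over $m<T$ and taking expectations proves the bound.

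For the last claim, take $K=\lceil225kpG^2B^2/\epsilon^2\rceil$, and choose $T$ so that the final term is at most $\epsilon/3$. ∎

### 4.2. Positive Tensors with an Unknown Simplicial Complex

The loss used in [1] is $I(\phi)=\mathbb E(\phi_x-y\log\phi_x)$. Up to a constant, it is the I-divergence from $\psi$ to $\phi$. The boundedness assumptions of [1] imply the following.

**A4.** For known constants $M>1$ and $\mu\ge1$, we have $M^{-1}\le\psi_x\le M$ and $0\le y\le\mu M$.

**Corollary 4.2.** *Suppose* **A1**, **A4** *hold. Let $\mathcal F$ be either of the following classes of tensors with entries in $[M^{-1},M]$:*

*(i) those with a hierarchical decomposition along some simplicial complex $\Gamma$ with $\rho(\Gamma)\le k$;*

*(ii) those of rank at most $k$.*

*In time polynomial in $p,r,k,M,\mu,1/\epsilon$, one can compute a tensor $\hat\psi$ with entries in $[M^{-1},M]$ such that*
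$$\mathbb EI(\hat\psi)\le\inf_{\phi\in\mathcal F}I(\phi)+\epsilon .$$
*It is represented as a fixed scalar function applied entrywise to a tensor train. If $\psi\in\mathcal F$, then $\mathbb E\|\psi-\hat\psi\|^2\le2M\epsilon$.*

*Proof.* For (i), let $[u]$ denote $u$ clipped to $[-\log M,\log M]$. Define $\ell$ by $\ell(y,0)=1$ and $\ell'(y,u)=e^{[u]}-y$. Then **A3** holds with $G=\mu M$ and $L=M$, and $\ell(y,u)=e^u-yu$ on the interval. By Proposition 2.1, every $\phi\in\mathcal F$ has $\log\phi\in\mathcal H(k,0,\log M)$, and $R(\log\phi)=I(\phi)$.

The conditional risk at $x$ has derivative $e^{[u]}-\psi_x$. This is nonpositive below the interval and nonnegative above it, so clipping does not increase $R$. Apply Theorem 4.1 and return $\hat\psi=e^{[u_T]}$.

For (ii), clip to $[M^{-1},M]$ instead. Define $\ell$ by $\ell(y,1)=1$ and $\ell'(y,u)=1-y/[u]$. Then **A3** holds with $G=\mu M^2$ and $L=\mu M^3$, and $\ell(y,u)=u-y\log u$ on the interval. We have $\mathcal F\subseteq\mathcal H(k,0,M)$, and clipping again does not increase $R$. Return $\hat\psi=[u_T]$.

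Finally, $I(\hat\psi)-I(\psi)=\mathbb E_x\big(\psi_x\log(\psi_x/\hat\psi_x)-\psi_x+\hat\psi_x\big)$. This is at least $\|\psi-\hat\psi\|^2/(2M)$, because $a\log a$ has second derivative at least $1/M$ on $(0,M]$. ∎

Under **A1**, part (i) solves the completion problem for general simplicial complexes, with no incoherence condition. It estimates the tensor but does not identify the complex.

The same argument competes with the norm ball of [5], which contains tensors of arbitrarily large rank. Let $\mathcal C_\lambda$ be $\lambda$ times the convex hull of the tensor products of $\{0,1\}$-valued vectors.

**Corollary 4.3.** *Under* **A1**, **A2**, *a tensor $\hat\psi$ with*
$$\mathbb E\|\psi-\hat\psi\|^2\le\min_{h\in\mathcal C_\lambda}\|\psi-h\|^2+2\epsilon$$
*can be computed in time polynomial in $p,r,\lambda,1/\epsilon$.*

*Proof.* Clip to $[-1,1]$, and take $\ell(y,0)=0$ and $\ell'(y,u)=[u]-y$. Then $G=2$ and $L=1$. We have $2R(u)\le\|\psi-u\|^2-\|\psi\|^2$, with equality when $u=[u]$, and clipping does not increase $R$. Since $\mathcal C_\lambda\subseteq\mathcal H(1,0,\lambda)$, Theorem 4.1 applies with $\hat\psi=[u_T]$. ∎

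### 4.3. Comparison with Independent Sampling

The estimators of [1, 5] use independent random entries. With such data, our guarantees would solve the problem of learning parities with noise, for which no polynomial-time algorithm is known [4]. In that problem one must recover $S\subseteq[p]$ from pairs $(x,b)$. Here $x$ is uniform on $\{\pm1\}^p$, and $b$ equals $\chi_S(x)=\prod_{i\in S}x_i$ with probability $3/4$ and $-\chi_S(x)$ otherwise.

**Proposition 4.4.** *If Corollary 4.2(ii) held for an algorithm using only independent uniform entries, then noisy parities would be learnable in polynomial time. The same holds for Corollary 4.2(i) and parities with $|S|\le\log_2p$.*

*Proof.* The measurement $y=1+b$ has mean $\psi_x=1+\chi_S(x)/2$, and **A4** holds with $M=2$ and $\mu=1$. This tensor has rank at most two. It also has a hierarchical decomposition whose facets are $S$ and the remaining singletons, with effective dimension at most $2^{|S|}+2p$.

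Take $\epsilon=1/4000$. With probability at least $0.9$, we get $\|\psi-\hat\psi\|^2\le0.01$. In that case $\mathrm{sign}(\hat\psi-1)$ differs from $\chi_S$ on at most 4% of the cube. Comparing its values at a random point and at that point with coordinate $i$ flipped decides whether $i\in S$ with probability at least $0.92$. Majority votes over repeated trials recover $S$. ∎

## 5. Classification with Categorical Variables

As observed in [1], a regression function of $p$ categorical predictors is a tensor. Assumption **A1** then says that the experimenter chooses which combinations of predictors to test. For responses $y\in\{\pm1\}$, this is learning with membership queries under a product distribution. We write $\mathrm{err}(c)=\mathbb P(c(x)\ne y)$, and make no assumption on the law of $y$ given $x$.

**Theorem 5.1.** *Suppose* **A1** *holds with $y\in\{\pm1\}$. Let $B\ge1$, $d\ge1$ and $0<\epsilon<1$. In time polynomial in $r$ and $(2pdB/\epsilon)^d$, one can compute a classifier $\hat c$ such that*
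$$\mathbb E\,\mathrm{err}(\hat c)\le\tfrac12\,\mathbb E(1-yh_x)_++\epsilon$$
*for every $h=\sum_jw_jh_j$ with $\sum_j|w_j|\le B$, where each $h_j$ is a $\{\pm1\}$-valued function of $d$ threshold functions.*

*Proof.* Define $\omega(a)$ to be $0$ for $a\le0$, to be $a^2/(2\epsilon)$ for $0\le a\le\epsilon$, and to be $a-\epsilon/2$ for $a\ge\epsilon$. Then $a_+-\epsilon/2\le\omega(a)\le a_+$. The loss $\ell(y,u)=\omega(1-yu)$ satisfies **A3** with $G=1$ and $L=1/\epsilon$.

Let $q=\lceil36pdB^2/\epsilon^2\rceil$. Proposition 2.2 shows that $h\in\mathcal H(q^d,\epsilon/(3B),B)$. Theorem 4.1 therefore gives
$$\mathbb E(1-yu_T(x))_+\le\mathbb E(1-yh_x)_++3\epsilon/2 .$$

Draw $\vartheta$ uniformly from $[-1,1]$, and return $\hat c=\mathrm{sign}(u_T-\vartheta)$. For fixed $(x,y)$, this errs with probability $\frac12(1-y[u_T(x)])$, where the brackets clip to $[-1,1]$. That probability is at most $\frac12(1-yu_T(x))_+$. ∎

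**Corollary 5.2.** *With membership queries under any known product distribution on $\mathcal R$, the following hold.*

*(i) For arbitrary labels, expected error within $\epsilon$ of the best threshold function is attained in time $\mathrm{poly}(p,r,1/\epsilon)$. The same holds for the best function of $d$ threshold functions, in time $\mathrm{poly}(r,(2pd/\epsilon)^d)$.*

*(ii) Suppose $y=\mathrm{sign}(\sum_{j\ge1}w_jh_j(x)-w_0)$, with threshold functions $h_j$ and integers satisfying $\sum_{j\ge0}|w_j|\le W$. Then expected error $\epsilon$ is attained in time $\mathrm{poly}(p,r,W,1/\epsilon)$. This covers all depth-two majority circuits of polynomial size.*

*(iii) Intersections of $s$ threshold functions are learned to expected error $\epsilon$ in time $\mathrm{poly}(p,r,s,1/\epsilon)$.*

*Proof.* For (i), take $B=1$, and note that $\frac12\mathbb E(1-yh_x)_+=\mathrm{err}(h)$ when $h$ is $\{\pm1\}$-valued.

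For (ii), take $h=2(\sum_{j\ge1}w_jh_j-w_0)+1$. Then $yh_x\ge1$ everywhere. Constants are threshold functions, so Theorem 5.1 applies with $d=1$ and $B=2W+1$.

Part (iii) is the case $w_1=\cdots=w_s=1$ and $w_0=s$. ∎

**Corollary 5.3.** *Corollary 5.2 also holds for halfspaces in $\mathbb R^p$ under the standard Gaussian distribution, with $r$ deleted from the running times.*

*Proof.* Cut each axis into $r$ intervals of equal probability. Measure a cell of the resulting grid by querying a Gaussian point conditioned to lie in it. This gives **A1** with uniform $\pi$. Evaluating a halfspace at fixed representatives of the intervals gives a threshold function on the grid.

After reflecting axes, a halfspace is monotone. Along each diagonal chain of cells, it is then nonconstant on at most one cell. There are at most $pr^{p-1}$ such chains, so the halfspace and its grid version disagree with probability at most $p/r$. Passing to grid versions therefore changes $\frac12\mathbb E(1-yh_x)_+$ by at most $Bdp/r$. Take $r=\lceil Bdp/\epsilon\rceil$, apply Theorem 5.1, and rescale $\epsilon$. ∎

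The earlier bounds we know are as follows. Agnostic learning of halfspaces takes time $p^{\mathrm{poly}(1/\epsilon)}$ from random examples [18], and time $\mathrm{poly}(p)\,2^{\mathrm{poly}(1/\epsilon)}$ with queries under the Gaussian distribution [7]. Functions of $s$ halfspaces on the cube are learned from noiseless queries in time $(ps/\epsilon)^{O(s)}$ [11]. Depth-two majority circuits were known to be distinguishable from random functions [20], and to be learnable on average over a distribution of circuits [19]. Corollary 5.2 does for threshold functions what Jackson's algorithm [15] and the agnostic learner of [10] do for parities and decision trees.

## 6. Conclusion

We showed that polynomially many entries and polynomial time suffice to match the best rank-$k$ approximation of any bounded tensor, and the best hierarchical decomposition of a positive tensor. The same algorithm learns halfspaces agnostically and learns depth-two majority circuits from queries. Positivity enters only through the I-divergence and the logarithm, since the sweep itself needs only bounded measurements.

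Several limitations remain. The polynomial exponents are large and have not been optimized, and we report no numerical experiments. Errors are measured under a product distribution. The output is a tensor train and does not reveal CP factors or facets. It is also open whether one can compete with tensors whose train rank is small only in an unknown ordering of the indices.

## References

[1] A. Aswani, *Low-rank approximation and completion of positive tensors*, SIAM J. Matrix Anal. Appl., 37 (2016); arXiv:1412.0620.

[2] A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, and E. Tang, *Learning the closest product state*, STOC, 2025.

[3] B. Barak and A. Moitra, *Noisy tensor completion via the sum-of-squares hierarchy*, COLT, 2016.

[4] A. Blum, A. Kalai, and H. Wasserman, *Noise-tolerant learning, the parity problem, and the statistical query model*, J. ACM, 50 (2003).

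[5] C. Bugg, C. Chen, and A. Aswani, *Nonnegative tensor completion via integer optimization*, NeurIPS, 2022; arXiv:2111.04580.

[6] V. de Silva and L.-H. Lim, *Tensor rank and the ill-posedness of the best low-rank approximation problem*, SIAM J. Matrix Anal. Appl., 30 (2008).

[7] I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, and N. Zarifis, *Agnostically learning multi-index models with queries*, FOCS, 2024.

[8] V. Feldman, *Distribution-specific agnostic boosting*, ICS, 2010.

[9] O. Goldreich and L. Levin, *A hard-core predicate for all one-way functions*, STOC, 1989.

[10] P. Gopalan, A. Kalai, and A. Klivans, *Agnostically learning decision trees*, STOC, 2008.

[11] P. Gopalan, A. Klivans, and R. Meka, *Learning functions of halfspaces using prefix covers*, COLT, 2012.

[12] C. Haberstich, A. Nouy, and G. Perrin, *Active learning of tree tensor networks using optimal least squares*, SIAM/ASA J. Uncertain. Quantif., 11 (2023).

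[13] E. Hazan and K. Singh, *Boosting for online convex optimization*, ICML, 2021.

[14] C. Hillar and L.-H. Lim, *Most tensor problems are NP-hard*, J. ACM, 60 (2013).

[15] J. Jackson, *An efficient membership-query algorithm for learning DNF with respect to the uniform distribution*, J. Comput. System Sci., 55 (1997).

[16] M. Jaggi, *Revisiting Frank–Wolfe: projection-free sparse convex optimization*, ICML, 2013.

[17] A. Kalai and V. Kanade, *Potential-based agnostic boosting*, NeurIPS, 2009.

[18] A. Kalai, A. Klivans, Y. Mansour, and R. Servedio, *Agnostically learning halfspaces*, SIAM J. Comput., 37 (2008).

[19] A. Karchmer, *Distributional PAC-learning from Nisan's natural proofs*, ITCS, 2024.

[20] M. Krause and S. Lucks, *Pseudorandom functions in TC⁰ and cryptographic limitations to proving lower bounds*, Comput. Complexity, 10 (2001).

[21] A. Krishnamurthy and A. Singh, *Low-rank matrix and tensor completion via adaptive sampling*, NeurIPS, 2013.

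[22] E. Kushilevitz and Y. Mansour, *Learning decision trees using the Fourier spectrum*, SIAM J. Comput., 22 (1993).

[23] H. Luo, A. Ma, L. Stephan, and Y. Zhu, *Wedge sampling: efficient tensor completion with nearly-linear sample complexity*, preprint, 2026.

[24] A. Mahankali, D. Woodruff, and Z. Zhang, *Near-linear time and fixed-parameter tractable algorithms for tensor decompositions*, ITCS, 2024.

[25] R. Meka and D. Zuckerman, *Pseudorandom generators for polynomial threshold functions*, SIAM J. Comput., 42 (2013).

[26] A. Nouy, *Higher-order principal component analysis for the approximation of tensors in tree-based low-rank formats*, Numer. Math., 141 (2019).

[27] I. Oseledets, *Tensor-train decomposition*, SIAM J. Sci. Comput., 33 (2011).

[28] I. Oseledets and E. Tyrtyshnikov, *TT-cross approximation for multidimensional arrays*, Linear Algebra Appl., 432 (2010).

[29] D. Savostyanov, *Quasioptimality of maximum-volume cross interpolation of tensors*, Linear Algebra Appl., 458 (2014).
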